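# An exact formula for the measure of shrinking Bowen balls, and its sharp regularity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $C^{1+\beta}$ map and every compactly supported invariant measure $\mu$, we prove that at almost every point
$$\mu B(x,n,\varepsilon)=\mu B(x,\varepsilon)\,e^{-nh(x)+o(n+|\log\varepsilon|)}$$
as $\varepsilon\to0$, uniformly in $n$. The map may be non-invertible and have critical points, and the measure may have zero Lyapunov exponents. This determines the upper and lower $r$-neutralized local entropies for every $r>0$. The proof also shows that ergodic hyperbolic measures of such maps are exact dimensional. The Hölder hypothesis is optimal: for every non-Hölder modulus of continuity of the derivative, there is a surface diffeomorphism with a zero-entropy measure of positive neutralized local entropy.

## 1. Introduction

Let $M$ be a connected smooth Riemannian manifold without boundary, $f:M\to M$ a $C^1$ map, and $\mu$ an invariant Borel probability measure with compact support. Put
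$$B(x,n,\varepsilon)=\{y:\operatorname{dist}(f^ix,f^iy)\le\varepsilon\text{ for }0\le i\le n\},\qquad B(x,\varepsilon)=B(x,0,\varepsilon).$$
Let $h(x)$ be the entropy of the ergodic component of $x$. It is bounded, and by the Brin–Katok theorem [BK],
$$h(x)=\lim_{\varepsilon\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu B(x,n,\varepsilon)\quad\text{a.e.}\tag{1.1}$$

Let $\overline d(x)$ and $\underline d(x)$ be the upper and lower limits of $\log\mu B(x,\varepsilon)/\log\varepsilon$ as $\varepsilon\to0$. Let $m_0(x)$ be the multiplicity of the zero Lyapunov exponent. We call $\mu$ *hyperbolic* if $m_0=0$ a.e.; the exponent $-\infty$ is allowed.

The *$r$-neutralized local entropies* $\overline h^r(x)$ and $\underline h^r(x)$ are the upper and lower limits of $-\frac1n\log\mu B(x,n,e^{-rn})$. The *neutralized local entropy* is $\mathcal E_\mu(x)=\lim_{r\to0}\overline h^r(x)$.

### Previous results

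The following are known for $C^{1+\beta}$ diffeomorphisms of closed manifolds. Here $d^u,d^s$ are the unstable and stable dimensions of Ledrappier and Young [LY].

* Ben Ovadia and Rodriguez Hertz [BR] introduced $\mathcal E_\mu$ and proved that $\mathcal E_\mu=h$ a.e. They deduced $\underline d\ge d^u+d^s$, complementing the bound $\overline d\le d^u+d^s+m_0$ of [LY].
* Ben Ovadia [BO] proved that the analogue of $\overline h^r$ for conditional measures on unstable leaves equals $h+rd^u$.
* Dong and Qiao [DQ] proved that $\overline h^r=\underline h^r=h+r(d^u+d^s)$ for hyperbolic measures. For general measures they proved the inequality $\overline h^r\le h+r(d^u+d^s+m_0)$.

Chen, Xie and Zhou [CXZ] recently obtained formulas for a different $r$-neutralized quantity, which also counts orbits that are not $\mu$-typical.

Exact dimensionality of ergodic hyperbolic measures is due to Barreira, Pesin and Schmeling [BPS] for diffeomorphisms, to Shu [S] for $C^2$ endomorphisms without critical points, and to Brown and Lee [BL] for stationary measures of random diffeomorphisms.

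### New results

**Theorem A.** *Let $f$ be a $C^{1+\beta}$ map, $0<\beta\le1$, and let $\mu$ be any invariant probability measure with compact support. For $\mu$-a.e. $x$,*
$$\lim_{\varepsilon\to0}\ \sup_{n\ge0}\ \frac1{n+|\log\varepsilon|}\left|\log\frac{\mu B(x,\varepsilon)}{\mu B(x,n,\varepsilon)}-nh(x)\right|=0.\tag{1.2}$$
*In particular, for a.e. $x$ and all $r>0$,*
$$\overline h^r(x)=h(x)+r\,\overline d(x),\qquad \underline h^r(x)=h(x)+r\,\underline d(x),\qquad \mathcal E_\mu(x)=h(x).\tag{1.3}$$

No invertibility, hyperbolicity or ergodicity is assumed, and there is no condition on the critical set. For diffeomorphisms, (1.3) replaces the inequality of [DQ] by an identity. Both dimensions are needed in it, since they can differ when there is a zero exponent [LM]. For general maps, even the equality $\mathcal E_\mu=h$ is, to my knowledge, new.

**Theorem B.** *Under the same hypotheses, $\overline d(x)-\underline d(x)\le m_0(x)$ a.e. In particular, if $\mu$ is ergodic and hyperbolic, then it is exact dimensional.*

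For diffeomorphisms this follows from the results quoted above. What is new is that it holds for arbitrary maps.

A *modulus* is a continuous, concave, nondecreasing function $\kappa$ on $[0,\infty)$ that vanishes exactly at $0$. A map is $C^{1,\kappa}$ if its derivative has modulus of continuity $O(\kappa)$.

**Theorem C.** *Let $\kappa$ be a modulus that is not $O(t^\beta)$ at $0$ for any $\beta>0$, and let $\varepsilon_n\to0$ be any positive sequence. There is a $C^{1,\kappa}$ diffeomorphism of $\mathbb R^2$, equal to the identity outside a disc, with a compactly supported ergodic measure $\mu$ of zero entropy such that*
$$\limsup_{n\to\infty}-\tfrac1n\log\mu B(x,n,\varepsilon_n)\ge\log2\qquad\text{for all }x\in\operatorname{supp}\mu.$$
*With $\varepsilon_n=1/n$ this gives $\mathcal E_\mu\ge\log2>0=h$.*

The example can be placed in any surface. Thus the identity $\mathcal E_\mu=h$ of [BR] holds for all $C^{1,\kappa}$ diffeomorphisms **if and only if** $\kappa(t)=O(t^\beta)$ for some $\beta>0$. In particular, it fails in class $C^1$.

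### Method and credit

We code orbits by a partition of finite entropy and ask how well the symbol at time $t$ can be predicted from the earlier symbols and from the initial position, known to precision $e^{-k}$. Asymptotically, the answer depends only on $k/t$. Knowing the orbit to that precision on all of $[0,n]$ delays this prediction curve by $n$ steps, and the delay is worth $nh$ units of information. No invariant manifolds or holonomies are used.

The partition is built by Mañé's return-time device [M]. The prediction entropies are modelled on the partial entropies of [LY] and on Thieullen's $\alpha$-entropy [T]. The likelihood-ratio argument is of the kind used by Algoet and Cover [AC]. Theorem C combines small horseshoes made by oscillating perturbations (cf. [DN]), periodic orbits converging to an odometer (cf. [BCS]), and the anti-integrable construction of orbits [AA].

## 2. Preliminaries

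In Sections 2–6, $f$ and $\mu$ are as in Theorem A.

### 2.1. The linear cocycle

Let $K=\operatorname{supp}\mu$. Embed $M$ smoothly in some $\mathbb R^\nu$ so that $\operatorname{diam}K\le1$. On $K$ the Riemannian and Euclidean distances are bi-Lipschitz equivalent. Extend $f$ to a tubular neighbourhood by composing it with a smooth retraction onto $M$. This only adds exponents equal to $-\infty$. There is $L\ge1$ such that $f|_K$ is $L$-Lipschitz, $\|Df\|\le L$ on $K$, and
$$|fy-fz-Df(x)(y-z)|\le L\max(|y-x|,|z-x|)^\beta\,|y-z|\qquad(x,y,z\in K).\tag{2.1}$$

Let $(\Omega,P,\sigma)$ be the natural extension. Its points are the full orbits $\omega=(x_i)_{i\in\mathbb Z}$ in $K$, and $\sigma$ is the shift. Let $\mathcal I$ be the invariant $\sigma$-algebra, and write $\bar\varphi=E[\varphi\mid\mathcal I]$. Put $A_i=Df(x_i)$ and $A^n(\omega)=A_{n-1}\cdots A_0$.

We use the Oseledets theorem for possibly singular matrices over an invertible base [FLQ], together with the usual subexponential bounds on its constants and projections [DF], in the following form.

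**Fact.** *Suppose that $P$ is ergodic and no exponent lies in $[\alpha-3\theta,\alpha+3\theta]$, where $\theta>0$. Let $E^<$ and $E^>$ be the sums of the Oseledets spaces with exponents below and above $\alpha$. Then $\mathbb R^\nu=E^<\oplus E^>$ a.e. The associated projections $\Pi^<,\Pi^>$ commute with the cocycle, which is invertible on $E^>$. For a.e. $\omega$ there is $c<\infty$ such that, for all $n\ge0$,*
$$\|A^n(\sigma^{-n}\omega)\Pi^<(\sigma^{-n}\omega)\|\le ce^{(\alpha-2\theta)n},\qquad \|(A^n(\omega)|_{E^>})^{-1}\Pi^>(\sigma^n\omega)\|\le ce^{-(\alpha+2\theta)n}.\tag{2.2}$$

When $P$ is not ergodic, we apply this to its ergodic components.

A finite measurable function $G\ge1$ is *tempered* if $\log G(\sigma^n\omega)=o(|n|)$ a.e. This holds whenever $G\circ\sigma/G$ or $G\circ\sigma^{-1}/G$ is bounded above. Indeed, the ergodic theorem for functions bounded on one side then shows that $n^{-1}\log G\circ\sigma^{\pm n}$ converges a.e. in the extended reals, and this sequence tends to $0$ in probability.

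### 2.2. Grids

Translate the dyadic grids by a common vector, and let $\partial_m$ be the union of the faces of the cubes of side $2^{-m}$. For a uniformly random translation in $[0,1)^\nu$, a given point is within $m^{-4}2^{-m}$ of $\partial_m$ with probability at most $2\nu m^{-4}$. We may therefore fix a translation for which
$$\sum_m m^2\,\mu\{x:\operatorname{dist}(x,\partial_m)\le m^{-4}2^{-m}\}<\infty.$$

For real $s\ge0$, let $X_i^s(\omega)$ be the half-open grid cube that contains $x_i$ and has side in $(e^{-s}/2,e^{-s}]$. Thus $X_i^{s'}$ determines $X_i^s$ when $s'\ge s$. By invariance and Borel–Cantelli, for a.e. $\omega$ and all large $s$,
$$|i|\le s^2,\quad |y-x_i|\le s^{-5}e^{-s}\quad\Longrightarrow\quad y\in X_i^s(\omega).\tag{2.3}$$
For an interval $J$ of integers, write $X_J^s=(X_i^s)_{i\in J}$, and similarly for other processes.

### 2.3. Information

For a countable-valued random variable $V$ and a $\sigma$-algebra $\mathcal F$, let $I(V\mid\mathcal F)(\omega)$ be $-\log P(V=v\mid\mathcal F)(\omega)$ evaluated at $v=V(\omega)$. We also write $I(V)$ and $I(V\mid Z)$. These functions are nonnegative and satisfy the chain rule pointwise a.e.

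**Lemma 1.** *Let all the objects below depend on $\ell\in\mathbb N$. Each inequality holds almost surely for all large $\ell$.*

*(a) Let $J$ be a finite interval and $(\mathcal H_t)$ an increasing family of $\sigma$-algebras. Let $V_t$ be countable-valued and $\mathcal H_{t+1}$-measurable, and let $\pi_t$ be an $\mathcal H_t$-measurable probability vector. Then*
$$\sum_{t\in J}I(V_t\mid\mathcal H_t)\le-\sum_{t\in J}\log\pi_t(V_t)+2\log\ell.$$

*(b) If $\mathcal F\subset\mathcal F'$, then $I(V\mid\mathcal F')\le I(V\mid\mathcal F)+2\log\ell$.*

*(c) If $Z$ is countable-valued and $V$ takes $N(\omega)<\infty$ values on the $Z$-atom of $\omega$, then $I(V\mid Z)\le\log N+2\log\ell$.*

*Proof.* By successive conditioning, $\prod_{t\in J}\pi_t(V_t)e^{I(V_t\mid\mathcal H_t)}$ has expectation at most $1$. Markov's inequality and Borel–Cantelli give (a). Parts (b) and (c) are one-step cases: take for $\pi$ the conditional law of $V$ given $\mathcal F$, or the uniform law on the $N$ values. ∎

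In particular, $I(X_0^k)\le\nu k+o(k)$ a.s.

A *code* is a process $Y_i=Y_0\circ\sigma^i$, where $Y_0$ is countable-valued and has finite entropy. Put $h_Y=\overline{I(Y_0\mid Y_{<0})}$. By the Shannon–McMillan–Breiman theorem, $I(Y_{[0,n]})/n$ and $I(Y_{[-n,-1]})/n$ converge a.s. to $h_Y$, which is the entropy of the process in the ergodic component. Hence $h_Y\le h$. If $Y_0$ determines $X_0^s$, then $h_Y\ge h_{X^s}$. Also $h_{X^s}\uparrow h$ as $s\to\infty$.

## 3. A maximum principle

Call $\alpha\in\mathbb R$ *admissible* if, almost surely, neither $\alpha$ nor $-\alpha$ is a Lyapunov exponent. All but countably many numbers are admissible. The Hölder hypothesis is needed only for the next proposition.

**Proposition 2.** *Let $\mathcal A$ be a finite set of admissible numbers and let $\eta>0$. There are a code $Y$, an invariant set $\Omega'$ with $P(\Omega')>1-\eta$, and a tempered function $C$ on $\Omega'$ with the following property. If $\omega\in\Omega'$, and two orbits $(y_i),(z_i)\in\Omega$ have the same value of $Y_{[a,b]}$ as $\omega$, then for $\alpha\in\mathcal A$ and $a\le i\le b$,*
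$$|y_i-z_i|\le\max\big\{C(\sigma^a\omega)e^{\alpha(i-a)}|y_a-z_a|,\ C(\sigma^b\omega)e^{\alpha(i-b)}|y_b-z_b|\big\}.\tag{3.1}$$

*Proof.* The conclusion persists when the code is refined, so it suffices to treat one $\alpha$. Let $4\theta(\omega)$ be the minimum of $1$ and the distance from $\alpha$ to the exponents at $\omega$. This is an invariant function, positive a.e.

*The linear estimate.* For a finitely supported sequence $(v_j)$ in $\mathbb R^\nu$, put $w_j=v_j-A_{j-1}v_{j-1}$. Telescoping gives
$$v_0=\sum_{n\ge0}A^n(\sigma^{-n}\omega)\Pi^<w_{-n}-\sum_{n\ge1}(A^n(\omega)|_{E^>})^{-1}\Pi^>w_n.$$
By (2.2), there is a.e. a finite $G(\omega)\ge1$ such that
$$|v_0|\le G(\omega)\max_j e^{-\alpha j-\theta|j|}|w_j|\tag{3.2}$$
for all such sequences. Take the least such $G\ge1$. It is measurable, since it suffices to test rational sequences.

From $|v_1|\le L|v_0|+|w_1|$ we get $G\circ\sigma\le(Le^{|\alpha|+1}+1)G$, so $G$ is tempered. Hence $\tilde G=\sup_i e^{-\theta|i|}G\circ\sigma^i$ is finite. It satisfies $\tilde G\circ\sigma^{\pm1}\le e\tilde G$, so it is tempered too. Applying (3.2) at every $\sigma^i\omega$ gives
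$$\max_i e^{-\alpha i}|v_i|\le\max_j\tilde G(\sigma^j\omega)e^{-\alpha j}|w_j|.\tag{3.3}$$

*The code.* Choose $m$ with $P(\tilde G\le m)>1-\eta$. Let $\Omega'$ be the set of orbits that visit $\{\tilde G\le m\}$ infinitely often in both directions, with an invariant null set removed. Let $\Lambda=\Omega'\cap\{\tilde G\le m\}$, and let $N\ge1$ be the first return time to $\Lambda$. Choose $c$ so large that
$$me^{n}\,e^{|\alpha|}L\,\big(\sqrt\nu\,L^ne^{-cn}\big)^\beta\le\tfrac12\qquad\text{for all }n\ge1.\tag{3.4}$$
Set $Y_0=(N,X_0^{cN})$ on $\Lambda$, and $Y_0=*$ elsewhere. By Kac's lemma, $\int_\Lambda N\,dP\le1$, so $N$ has finite entropy. Given $N$, the cube has $O(e^{\nu cN})$ possible values. Hence $Y_0$ has finite entropy.

*The nonlinear estimate.* Put $v_i=y_i-z_i$ on $[a,b]$ and $v_i=0$ elsewhere. Suppose first that $\sigma^a\omega\in\Lambda$. For $a\le j<b$, let $t\in[a,j]$ be the last time with $\sigma^t\omega\in\Lambda$, and let $n=N(\sigma^t\omega)$. The three orbits have the same $Y_t$, so
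$$|y_j-x_j|,\ |z_j-x_j|\le\sqrt\nu\,L^ne^{-cn}.$$
Also $\tilde G(\sigma^{j+1}\omega)\le me^n$. By (2.1) and (3.4),
$$\tilde G(\sigma^{j+1}\omega)e^{-\alpha(j+1)}|w_{j+1}|\le\tfrac12e^{-\alpha j}|v_j|.$$
Unless $v=0$, none of these terms can attain the maximum on the right of (3.3). The remaining terms come from $w_a=v_a$ and $w_{b+1}=-A_bv_b$. Therefore
$$\max_ie^{-\alpha i}|v_i|\le\max\big\{me^{-\alpha a}|v_a|,\ Le^{|\alpha|+1}\tilde G(\sigma^b\omega)e^{-\alpha b}|v_b|\big\}.$$

In general, let $\tau\ge0$ be the first entrance time to $\Lambda$. Use the Lipschitz bound up to time $a+\tau(\sigma^a\omega)$, and the preceding estimate from then on. This proves (3.1) with
$$C=m(Le^{|\alpha|})^\tau+Le^{|\alpha|+1}\tilde G.$$
This function is tempered because $\tau\circ\sigma^{-1}\le\tau+1$. ∎

## 4. Prediction from a precise observation

Fix integers $R,T\ge3$, and choose admissible numbers
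$$\frac R{j+2}<\alpha_j<\frac R{j+1}\qquad(0\le j<T).$$
Let $Y,\Omega',C$ satisfy Proposition 2 for a set $\mathcal A$ containing all the $\pm\alpha_j$. From now on
$$k=R\ell,\qquad \ell\to\infty.$$
Error terms $o(\ell)$ may depend on $\omega$ and on all fixed parameters. By the ergodic theorem, if $\varphi\in L^1$, then the sum of $\varphi\circ\sigma^t$ over $c\ell<t\le(c+1)\ell$ is $\ell\bar\varphi+o(\ell)$ for fixed $c$. Any single term with $|t|=O(\ell)$ is $o(\ell)$.

**Proposition 3.** *There are invariant functions $0=H_0\le H_1\le H_2\le\dots\le h_Y$ with the following property. Put $S_m=H_0+\dots+H_{m-1}$. Fix integers $p,p'\ge0$ and $1\le m\le T$, and let*
$$n=p\ell,\qquad Z=\big(X^k_{[0,n]},\,Y_{[-p'\ell,n]}\big).$$
*Then almost surely on $\Omega'$,*
$$S_m\ell-o(\ell)\le I\big(Y_{(n,n+m\ell]}\mid Z\big)\le(S_m+2h)\ell+o(\ell).$$
*The same holds with time reversed, with other functions $H_j^-$ and $S_m^-$.*

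The essential point is that the $H_j$ do not depend on $p$ or $p'$.

*Proof.* For $j\ge1$, $q\ge1$ and $q\le Q\le\infty$, let $\mathcal F_t^{j,q,Q}$ be generated by
$$Y_{t-i}\quad(1\le i\le Q)\qquad\text{and}\qquad X_{t-i}^{Ri/j}\quad(q\le i\le Q).$$
Put $\varphi^{j,q,Q}=I(Y_0\mid\mathcal F_0^{j,q,Q})$. Since $Y_0$ has finite entropy, the martingale theorem for information functions gives $\varphi^{j,q,Q}\to\varphi^{j,q,\infty}$ in $L^1$ as $Q\to\infty$.

The $\sigma$-algebra $\mathcal F_0^{j,q,\infty}$ determines $x_{-i}$ up to an error tending to zero. It therefore determines the backward Birkhoff averages of all continuous functions on $\Omega$, and so contains $\mathcal I$ modulo null sets. Whenever $\mathcal F\vee\mathcal I\subset\mathcal F'$, Gibbs' inequality conditional on $\mathcal F'$ gives $\overline{I(Y_0\mid\mathcal F')}\le\overline{I(Y_0\mid\mathcal F)}$. Hence $\bar\varphi^{j,q,\infty}$ is nondecreasing in $j$ and in $q$, and is at most $h_Y$. Define
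$$H_j=\lim_{q\to\infty}\bar\varphi^{j,q,\infty}.$$

For $t>n$, let $\mathcal G_t$ be generated by $Z$ and $Y_{(n,t)}$. Put
$$J_j=(n+j\ell,\,n+(j+1)\ell],\qquad \Sigma_j=\sum_{t\in J_j}I(Y_t\mid\mathcal G_t).$$
We claim that, for $0\le j<T$,
$$H_j\le\liminf_{\ell\to\infty}\Sigma_j/\ell\le\limsup_{\ell\to\infty}\Sigma_j/\ell\le H_{j+2}.\tag{4.1}$$
Summing over $j<m$ then proves the proposition, by the chain rule and the bound $\sum_{j<m}H_{j+2}\le S_m+2h$.

*Lower bound.* We may assume $j\ge1$. Fix $q$, and let $\ell\ge q$. If $t\in J_j$ and $u\le n$, then $t-u\ge q$ and $R(t-u)/j\ge k$. Thus $\mathcal G_t\subset\mathcal F_t^{j,q,\infty}$. The latter $\sigma$-algebras increase with $t$ because the grids are nested. Apply Lemma 1(a) to them, taking for $\pi_t$ the conditional law of $Y_t$ given $\mathcal G_t$. We get
$$\Sigma_j\ge\sum_{t\in J_j}\varphi^{j,q,\infty}\circ\sigma^t-2\log\ell=\ell\,\bar\varphi^{j,q,\infty}-o(\ell).$$
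Now let $q\to\infty$.

*Upper bound.* Put $\alpha=\alpha_j$ and $\gamma=R/(j+2)<\alpha$. Let $\Gamma_q$ be the set of $\omega\in\Omega'$ such that, for every $i\ge q$, the closed ball of radius $C(\sigma^{-1}\omega)e^{-\alpha(i-1)}$ about $x_{-i}$ lies in $X_{-i}^{\gamma i}(\omega)$. By (2.3), $\Gamma_q$ increases to $\Omega'$ modulo null sets.

Fix $q\le Q<\infty$, and abbreviate $\mathcal F_t=\mathcal F_t^{j+2,q,Q}$ and $\varphi=\varphi^{j+2,q,Q}$. Both $\mathcal F_t$ and $\mathcal G_t$ come from countable partitions. Let $\omega\in\Omega'$, let $t\in J_j$ with $t\ge n+Q$, and let $(y_i)$ lie in the $\mathcal G_t$-atom of $\omega$. By (3.1) on $[n,t-1]$, for $1\le i\le Q$,
$$|y_{t-i}-x_{t-i}|\le\max\big\{\sqrt\nu\,C(\sigma^n\omega)e^{(\alpha(j+1)-R)\ell},\ C(\sigma^{t-1}\omega)e^{-\alpha(i-1)}\big\}.$$
The first term tends to zero, because $\alpha(j+1)<R$ and $C$ is tempered. The second is at least $e^{-\alpha Q}$. So for large $\ell$ the maximum is the second term, for all these $t$ and $i$. Consequently, if $\sigma^t\omega\in\Gamma_q$, the $\mathcal G_t$-atom of $\omega$ is contained in its $\mathcal F_t$-atom.

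Define a $\mathcal G_t$-measurable probability vector $\pi_t$ as follows. On a $\mathcal G_t$-atom contained in one $\mathcal F_t$-atom, use the conditional law of $Y_t$ on that $\mathcal F_t$-atom. On every other atom, use the law of $Y_0$. For a.e. $\omega\in\Omega'$, all large $\ell$, and all $t\in J_j$ with $t\ge n+Q$, we have shown that
$$-\log\pi_t(Y_t)\le\big(\varphi+1_{\Gamma_q^c}I(Y_0)\big)(\sigma^t\omega).$$
There are at most $Q$ other times in $J_j$. Each contributes at most $(\varphi+I(Y_0))(\sigma^t\omega)=o(\ell)$. Lemma 1(a) now gives
$$\limsup_{\ell\to\infty}\Sigma_j/\ell\le\bar\varphi^{j+2,q,Q}+\overline{1_{\Gamma_q^c}I(Y_0)}\qquad\text{a.e. on }\Omega'.$$
Let $Q\to\infty$ along a subsequence giving a.e. convergence, and then let $q\to\infty$. The last term tends to zero on the invariant set $\Omega'$. This proves (4.1).

The argument used only stationarity, (2.3) and (3.1). These are symmetric under $(i,\alpha)\mapsto(-i,-\alpha)$, which gives the time-reversed statement. ∎

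**Lemma 4.** *For any code $Y$ and any fixed integer $p\ge0$, almost surely $I(Y_{[0,p\ell]}\mid X^k_{[0,p\ell]})=o(\ell)$.*

*Proof.* For integers $s$, put $\psi_s=I(Y_0\mid X^s_{[-s,s]})$. The conditioning $\sigma$-algebras increase to the Borel $\sigma$-algebra, so $\psi_s\to0$ in $L^1$. For $k\ge s$, apply Lemma 1(a) with $\mathcal H_t$ generated by $X^k_{[0,p\ell]}$ and $Y_{[0,t)}$. If $s\le t\le p\ell-s$, let $\pi_t$ be the conditional law of $Y_t$ given $X^s_{[t-s,t+s]}$. At the remaining times, of which there are at most $2s$, use the law of $Y_0$. This bounds the information by $p\ell\bar\psi_s+o(\ell)$. Let $s\to\infty$ along a subsequence. ∎

## 5. Proof of Theorem A

### Step 1: the estimate for cubes

We show that, for all integers $R\ge3$ and $p\ge0$, almost surely
$$\limsup_{\ell\to\infty}\Big|\tfrac1\ell\, I\big(X^{R\ell}_{[0,p\ell]}\mid X_0^{R\ell}\big)-ph\Big|\le2h+\nu.\tag{5.1}$$
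Note that the bound does not depend on $R$ or $p$.

Assume $p\ge1$, the other case being trivial. Take $T>(R+1)p$ and an admissible $\alpha_*$ with
$$\frac R{T-p}<\alpha_*<\frac1p.$$
Take $Y$ and $\Omega'$ as in Section 4, with $\alpha_*\in\mathcal A$ and $P(\Omega')>1-\eta$. Refine $Y$ so that $Y_0$ determines $X_0^s$, for a fixed $s$. Write
$$X=X_0^k,\qquad X'=X^k_{[0,p\ell]},\qquad V=Y_{[0,T\ell]}.$$
Expanding $I(X',V\mid X)$ in two ways gives
$$I(X'\mid X)=I(V\mid X)-I(V\mid X')+I(X'\mid X,V).\tag{5.2}$$
By Lemma 4 and Proposition 3, a.e. on $\Omega'$ and up to $o(1)$,
$$\tfrac1\ell I(V\mid X)\in[S_T,S_T+2h],\qquad \tfrac1\ell I(V\mid X')\in[S_{T-p},S_{T-p}+2h].\tag{5.3}$$

Consider the last term of (5.2). If $(y_i)$ has the same $(X_0^{k+\ell},V)$ as $\omega\in\Omega'$, then (3.1) on $[0,T\ell]$ gives, for $0\le i\le p\ell$ and large $\ell$,
$$|y_i-x_i|\le e^{o(\ell)}\max\big\{e^{-k-(1-\alpha_*p)\ell},\ e^{-\alpha_*(T-p)\ell}\big\}\le k^{-5}e^{-k}.$$
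By (2.3), $X'$ is constant on this atom. The chain rule and Lemma 1(c) give
$$0\le I(X'\mid X,V)\le I(X_0^{k+\ell}\mid X,V)\le\nu\ell+o(\ell).\tag{5.4}$$

Since the $H_j$ are nondecreasing and at most $h$,
$$\frac pTS_T\le S_T-S_{T-p}\le ph.$$
Moreover, $I(V\mid X)\ge I(V)-I(X)\ge(Th_Y-\nu R)\ell-o(\ell)$. With (5.3), this gives $S_T\ge Th_{X^s}-\nu R-2h$.

By (5.2)–(5.4), a.e. on $\Omega'$ every limit point of $I(X'\mid X)/\ell$ lies in
$$\Big[\,ph_{X^s}-\frac{p(\nu R+2h)}T-2h,\ \ ph+2h+\nu\,\Big].$$
This conclusion does not involve $Y$. Letting $\eta\to0$, and then $s,T\to\infty$, proves (5.1).

### Step 2: from cubes to balls

Fix a typical $\omega$ and put $x=x_0$. Write
$$b(s,n)=-\log\mu B(x,n,e^{-s}),\qquad c(k,n)=I(X^k_{[0,n]})(\omega).$$
Fix $R$. For large real $s$, let $\ell_\pm=\lfloor(s\pm\sqrt s)/R\rfloor$ and $k_\pm=R\ell_\pm$. By (2.3) and the equivalence of the two distances on $K$,
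$$c(k_-,n)\le b(s,n)\le c(k_+,n)\qquad(0\le n\le k_-^2).\tag{5.5}$$
Lemma 1(c) gives $I(X_0^{m+1}\mid X_0^m)=O(\log m)$ for integers $m\to\infty$. Hence
$$c(k_+,0)-c(k_-,0)=O(\sqrt s\log s)=o(s).$$

Fix $U\ge1$ and consider $n\le Us$. Place $n$ between consecutive multiples $p\ell_\pm$ and $(p+1)\ell_\pm$. Only finitely many $p$ occur, and $c(k,n)$ is nondecreasing in $n$. So (5.1) gives, uniformly in these $n$,
$$|c(k_\pm,n)-c(k_\pm,0)-nh|\le(3h+\nu)\frac sR+o(s).$$
By (5.5), the same bound holds for $|b(s,n)-b(s,0)-nh|$. Since $R$ is arbitrary,
$$\sup_{n\le Us}|b(s,n)-b(s,0)-nh|=o(s)\qquad\text{for every }U.\tag{5.6}$$

### Step 3: long times

By (5.5), $b(s,0)\le\nu s+o(s)$. Suppose $n>Us$. By monotonicity in the radius and (5.6),
$$b(s,n)\le b(n/U,n)\le nh+\nu n/U+o(n).$$
Given $\delta>0$, (1.1) provides $s_1$ such that $b(s,n)\ge b(s_1,n)\ge n(h-\delta)$ for all $s\ge s_1$ and all large $n$. Thus, for all large $s$ and all $n>Us$,
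$$|b(s,n)-b(s,0)-nh|\le\Big(\frac{\nu+1}U+\delta\Big)n.$$
Since $U$ and $\delta$ are arbitrary, this and (5.6) prove (1.2).

Taking $\varepsilon=e^{-rn}$ in (1.2) gives
$$\frac{b(rn,n)}n=h+r\,\frac{b(rn,0)}{rn}+o(1).$$
Since $b(s,0)$ is monotone in $s$, the last ratio has upper and lower limits $\overline d(x)$ and $\underline d(x)$. Both are at most $\nu$. This proves (1.3). ∎

## 6. Proof of Theorem B

Take $R,T,Y,\Omega'$ as in Section 4. Put $X=X_0^k$ and $V=Y_{[-T\ell,T\ell]}$. Then
$$I(X)=I(V)-I(V\mid X)+I(X\mid V).\tag{6.1}$$

*The first term.* By Lemma 1(b), up to $o(\ell)$ the quantity $I(Y_{[0,T\ell]}\mid Y_{[-T\ell,-1]})$ lies between $I(Y_{[0,T\ell]}\mid Y_{<0})$ and $I(Y_{[0,T\ell]})$. Both are $Th_Y\ell+o(\ell)$, the former being a Birkhoff sum. Hence
$$I(V)=2Th_Y\ell+o(\ell).\tag{6.2}$$

*The second term.* We have
$$I(V\mid X)=I(Y_0\mid X)+I(Y_{(0,T\ell]}\mid X,Y_0)+I(Y_{[-T\ell,0)}\mid X,Y_{[0,T\ell]}).$$
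Lemma 4 and both time directions of Proposition 3 give, a.e. on $\Omega'$ and up to $o(1)$,
$$\tfrac1\ell I(V\mid X)\in[S_T+S_T^-,\ S_T+S_T^-+4h].\tag{6.3}$$

*The third term.* Let $\gamma=\alpha_{T-2}$, so that $R/T<\gamma<R/(T-1)$. Consider a typical $\omega\in\Omega'$ with no nonzero exponent in $[-\gamma,\gamma]$. Let $E^0$ be its Oseledets space of exponent zero, possibly trivial, and let $\Pi$ be the orthogonal projection onto $E^0$.

We claim that, for large $\ell$, any two orbits in the $(V,X_0^\ell)$-atom of $\omega$ satisfy
$$|y_0-z_0|\ge e^{-k}\quad\Longrightarrow\quad|\Pi(y_0-z_0)|\ge\tfrac12|y_0-z_0|.\tag{6.4}$$

Suppose there are counterexamples along a sequence $\ell\to\infty$, and put $u_i^\ell=(y_i-z_i)/|y_0-z_0|$. Apply (3.1) with $\gamma$ on $[0,T\ell]$, and with $-\gamma$ on $[-T\ell,0]$. Since $C(\sigma^{\pm T\ell}\omega)e^{k-\gamma T\ell}\to0$, for large $\ell$ we get
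$$|u_i^\ell|\le C(\omega)e^{\gamma|i|}\qquad(|i|\le T\ell).$$
The same applications of (3.1), with $\omega$ as one of the two orbits, show that $y_i,z_i\to x_i$ for every fixed $i$. Pass to a subsequence along which $u_i^\ell\to u_i$ for every $i$. By (2.1),
$$u_{i+1}=A_iu_i,\qquad |u_i|\le C(\omega)e^{\gamma|i|},\qquad |u_0|=1,\qquad|\Pi u_0|\le\tfrac12.$$
The second bound in (2.2), with $\alpha=\gamma$, shows that $u_0$ has no component with exponent above $\gamma$. The first, with $\alpha=-\gamma$, shows that it has none with exponent below $-\gamma$. So $u_0\in E^0$, a contradiction. This proves (6.4).

By (6.4), an $e^{-k}$-separated set of time-zero positions in this atom has $O(e^{m_0k})$ elements. Hence $X$ takes $O(e^{m_0k})$ values on the atom. By Lemma 1(c),
$$0\le I(X\mid V)=I(X_0^\ell\mid V)+I(X\mid V,X_0^\ell)\le\nu\ell+m_0k+o(\ell).\tag{6.5}$$

*Conclusion.* By (5.5), the upper and lower limits of $I(X)/k$ are $\overline d$ and $\underline d$. Thus (6.1)–(6.3) and (6.5) give
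$$\overline d-\underline d\le m_0+\frac{4h+\nu}R$$
at the points considered. As $P(\Omega')\to1$ and $T\to\infty$, the measure of the set of these points tends to $1$. Letting $R\to\infty$ proves the inequality.

Finally, invariance of $\mu$ and the Lipschitz property give $\underline d\circ f\le\underline d$. So $\underline d$ is a.e. constant when $\mu$ is ergodic. ∎

## 7. Proof of Theorem C

The notation of this section is independent of Sections 2–6. Write $[Df]_\kappa=\sup_{x\ne y}\|Df(x)-Df(y)\|/\kappa(|x-y|)$, and put
$$S(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad J=S(0).$$
The matrix $J$ is a rotation, and $S(-t)JS(t)=-J$.

A *stage* consists of a compactly supported smooth diffeomorphism $f$ of $\mathbb R^2$, a periodic orbit $(z_i)_{i\in\mathbb Z/p}$, a radius $\rho>0$ and a time $0<a<p$, such that:

1. the discs $B(z_i,\rho)$ are disjoint, and $f$ is affine with determinant $1$ on each of them;
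2. $Df^p(z_0)=J$;
3. $\Lambda:=\|Df^a(z_0)\|\ge2$.

We first explain how to pass from one stage to the next. In 7.1 and 7.2 we assume that the perturbation is a diffeomorphism, and that the old and new maps are $L$-Lipschitz for a fixed $L\ge1$. Both assumptions are arranged in 7.3.

### 7.1. The perturbation

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$Q=2^p,\qquad N=32Q,\qquad s=\tfrac14\rho L^{-p},\qquad \delta=\frac s{16QL},$$
and let $\xi_b=b/(2Q)$ for integers $|b|\le Q$. For a parameter $|c|\le2$, define
$$\phi(u)=c\,\chi(4Qu)+\sum_{0<|b|\le Q}\operatorname{sgn}(b)\,N(u-\xi_b)\,\chi\big(4Q(u-\xi_b)\big).$$
The summands have disjoint supports in $(-1,1)$. We have $|\phi|\le8$, $|\phi'|=O(Q)$ and $|\phi''|=O(Q^2)$, with absolute constants. On $|u-\xi_b|\le1/(8Q)$ the function $\phi$ is affine with slope $\operatorname{sgn}(b)N$, where $\operatorname{sgn}0=0$.

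Choose positively oriented orthonormal coordinates centred at $z_0$ and at $z_a$ in which $Df^a(z_0)=\operatorname{diag}(\Lambda,\Lambda^{-1})$. The matrix of $Df^p(z_0)$ is still $J$. In the coordinates at $z_a$, define
$$g(x,y)=\Big(x,\ y-\frac s\Lambda\,\phi\Big(\frac x{s\Lambda}\Big)\chi\Big(\frac y{s\Lambda}\Big)\Big),\qquad \tilde f=g\circ f.$$
Since $\Lambda\le L^p$, the map $g$ is supported in $B(z_a,\rho/2)$. For an absolute constant $C_0$,
$$\|Dg-I\|\le\eta:=C_0Q\Lambda^{-2},\qquad\|D^2g\|\le C_0Q^2/s.\tag{7.1}$$

In the coordinates at $z_0$,
$$\tilde f^p(su,sv)=\big(s(\phi(u)-v),\,su\big)\qquad\text{if }|u|,\ |v|,\ |\phi(u)-v|\le1.\tag{7.2}$$
Indeed, the first $p$ iterates under $f$ of the square $[-s,s]^2$ stay within $\rho/2$ of the periodic orbit, so $g$ acts only at time $a$. There $\chi(v/\Lambda^2)=1$, so $g$ sends $f^a(su,sv)$ to $f^a(su,s(v-\phi(u)))$. Now use $Df^p(z_0)=J$.

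### 7.2. The new periodic orbit

Choose $w\ge1$ such that $\varepsilon_{wp}<\delta/2$, and let $m\ge Q^w$ be even. Take a de Bruijn sequence of order $w$ on $\{1,\dots,Q\}$, that is, a sequence of period $Q^w$ in which every word of length $w$ occurs once per period. Let $b_0,\dots,b_{m-1}$ be its first $m$ terms, and form the cyclic word
$$(b_t)_{t\in\mathbb Z/(2m+1)}=(b_0,\dots,b_{m-1},\,0,\,-b_0,\dots,-b_{m-1}).$$
A word of length $w$ that contains $0$ or a change of sign occurs in it at most once. Any other word of length $w$ occurs at most $\lceil m/Q^w\rceil$ times. Hence
$$\text{every word of length }w\text{ occurs at most }(2m+1)Q^{-w}\text{ times.}\tag{7.3}$$

By the contraction principle on $[-1,1]^{2m+1}$, the cyclic system
$$u_t=\xi_{b_t}+\operatorname{sgn}(b_t)\,\frac{u_{t-1}+u_{t+1}}N$$
has a solution. It satisfies $|u_t-\xi_{b_t}|\le1/(16Q)$, and in particular $|u_t|<1$. Choose $c=u_{m-1}+u_{m+1}$. Then $\phi(u_t)=u_{t-1}+u_{t+1}$ for every $t$, including $t=m$.

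By (7.2), the points $\tilde z_{tp}=(su_t,su_{t-1})$ lie on a periodic orbit $(\tilde z_i)$ of $\tilde f$, indexed modulo $\tilde p=(2m+1)p$. It satisfies $|\tilde z_i-z_i|\le\rho/2$. Moreover,
$$|\tilde z_i-\tilde z_{i'}|\ge\delta\quad\text{if }i\not\equiv i'\ (\mathrm{mod}\ p),\ \text{ or if }i=tp,\ i'=t'p\text{ and }b_t\ne b_{t'}.\tag{7.4}$$

We check that this is a new stage, with
$$\tilde\rho=\tfrac18\delta L^{-\tilde p},\qquad\tilde a=mp.$$

*Condition 1.* Given two distinct indices, advance both by fewer than $\tilde p$ steps until the first equals $mp$. The symbol $0$ occurs only once, so (7.4) applies. Thus points with distinct indices are at least $\delta L^{-\tilde p}$ apart, and the new discs are disjoint.

Next, $f$ is affine on $B(\tilde z_i,\delta)$, and maps it into the disc of radius $s/(16Q)$ about $f(\tilde z_i)$. If $i+1\not\equiv a\pmod p$, then $g$ is the identity on that disc. Otherwise, on that disc $x/(s\Lambda)$ is within $1/(8Q)$ of a single $\xi_b$, and $|y/(s\Lambda)|\le\frac12$, so $g$ is an affine shear there. Hence $\tilde f$ is affine with determinant $1$ on $B(\tilde z_i,\delta)$.

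*Conditions 2 and 3.* By (7.2), $D\tilde f^p(\tilde z_{tp})=S(\operatorname{sgn}(b_t)N)$. Since $m$ is even,
$$D\tilde f^{\tilde p}(\tilde z_0)=S(-N)^mJS(N)^m=J.$$
The spectral radius of $S(N)$ is at least $N-1$, so $\tilde\Lambda=\|S(N)^m\|\ge(2Q)^m$.

### 7.3. Convergence in $C^{1,\kappa}$

Let $\tilde g$ be the perturbation made at the new stage, with any value of its parameter $c$. Here $\tilde Q=Q^{2m+1}$ and $\tilde s=\delta L^{-2\tilde p}/32$. By (7.1), for all large $m$,
$$\|D\tilde g-I\|\le\tilde\eta\le C_0Q\,4^{-m}\le2^{-m},\qquad\|D^2\tilde g\|\le E^m,$$
where $E>1$ does not depend on $m$. Since $\kappa(t)$ and $t/\kappa(t)$ are nondecreasing,
$$[D\tilde g]_\kappa\le\sup_{t>0}\frac{2\min(2^{-m},E^mt)}{\kappa(t)}=\frac{2^{1-m}}{\kappa((2E)^{-m})}.\tag{7.5}$$
The right side has lower limit $0$ along even $m$. Otherwise $\kappa((2E)^{-m})=O(2^{-m})$ along even $m$, and monotonicity would give $\kappa(t)=O(t^\beta)$ with $\beta=\log2/\log(2E)$. So we can choose $m$ to make both $\tilde\eta$ and $[D\tilde g]_\kappa$ as small as we wish.

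Start with a compactly supported smooth diffeomorphism $f_0$ that is affine near an orbit of period $2$. Let its derivatives there be $\Delta=\operatorname{diag}(\Lambda_0,\Lambda_0^{-1})$ and $J\Delta^{-1}$, with $\Lambda_0\ge2$ so large that $\eta_0=4C_0\Lambda_0^{-2}\le\frac14$. This is a stage with $a=1$. Put $L=2\operatorname{Lip}(f_0)$.

Construct $f_{j+1}=g_j\circ f_j$ inductively, choosing $m_j$ so that
$$\eta_{j+1}\le2^{-j-3},\qquad[Dg_{j+1}]_\kappa\le2^{-j}.$$
Each $g_j$ is a diffeomorphism because $\eta_j<1$. All the $f_j$ are $L$-Lipschitz because $\prod(1+\eta_j)<2$. This justifies the two standing assumptions.

The maps $f_j$ are supported in a common disc, their inverses are uniformly Lipschitz, and $\|Df_{j+1}-Df_j\|\le L\eta_j$. So they converge in $C^1$ to a diffeomorphism $f$. Also
$$[Df_{j+1}]_\kappa\le(1+\eta_j)[Df_j]_\kappa+L^2[Dg_j]_\kappa.$$
These seminorms are therefore bounded, and $f$ is $C^{1,\kappa}$.

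### 7.4. The measure

Let $(z_i^j)$, $p_j$ and $\rho_j$ be the data of stage $j$. For $\iota=(\iota_j)$ in the odometer $\varprojlim\mathbb Z/p_j$, define
$$\Phi(\iota)=\lim_{j\to\infty}z^j_{\iota_j}.$$
Since $|z_i^{j+1}-z_i^j|\le\rho_j/2$ and $\rho_{j+1}\le\rho_j/2$, the limit is uniform and $|\Phi(\iota)-z^j_{\iota_j}|\le\rho_j$. Thus $\Phi$ is continuous and $f(\Phi(\iota))=\Phi(\iota+1)$. Let $\mu$ be the image of Haar measure under $\Phi$. As a factor of an odometer, it is ergodic and has zero entropy. Its support is the image of $\Phi$.

Fix $j$. Use the notation of 7.1 and 7.2 for the passage from stage $j$ to stage $j+1$, and put $n=wp$. If $\Phi(\iota')\in B(\Phi(\iota),n,\varepsilon_n)$, then
$$\big|\tilde z_{\iota_{j+1}+i}-\tilde z_{\iota'_{j+1}+i}\big|\le\varepsilon_n+2\tilde\rho<\delta\qquad(0\le i\le n).$$
By (7.4), the indices $\iota_{j+1}$ and $\iota'_{j+1}$ are congruent modulo $p$, and they read the same symbols at the next $w$ multiples of $p$. By (7.3), this leaves at most $(2m+1)Q^{-w}$ possibilities for $\iota'_{j+1}$. Each has Haar measure $1/\tilde p$. Hence
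$$\mu B(\Phi(\iota),n,\varepsilon_n)\le Q^{-w}=2^{-n}.$$
These times $n=w_jp_j$ tend to infinity, which proves Theorem C. ∎
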